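# On the selection problem of branching random walk in a space-time random environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a branching random walk on $\mathbb R$ whose growth rate is perturbed by space-time white noise of strength $\sigma$, and keep only the $N$ rightmost particles of each generation. Without noise, selection lowers the speed by an amount of order $(\log N)^{-2}$; this is the Brunet–Derrida law. We prove that the law fails for every $\sigma>0$: the speed is
$$v-\frac{3\sigma^2}{4\log N}+O\big((\log N)^{-21/20}\big),$$
with $v$ explicit. If the particles are instead killed below a line of slope $v-\varepsilon$, the quenched survival probability is $\exp\{-(3\sigma^2/4+o(1))/\varepsilon\}$. Both results come from a quenched small deviation principle, whose rate we compute exactly for every width of the tube.

## 1 Introduction

### 1.1 Description of the model

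The environment is a space-time white noise $\xi$. Let $Z(s,x;t,y)$, $s<t$, be the fundamental solution of the Itô equation
$$\partial_tZ=\tfrac12\partial_y^2Z+\sigma Z\xi,\qquad Z(s,x;s,\cdot)=\delta_x .$$
Fix $r>0$. Given $\xi$, a particle of generation $n$ located at $x$ is replaced by the points of a Poisson process with intensity
$$e^rZ(n,x;n+1,y)\,dy,$$
independently of the other particles. This intensity is the mean density produced in one unit of time by Brownian particles with growth rate $r+\sigma\xi$. We call this process the *free system*. For $\sigma=0$ it is the usual branching random walk (BRW) with Poisson offspring and Gaussian steps.

The *$N$-system* starts from at least one and at most $N$ particles, and repeats the following steps.

(1) All particles reproduce as above.

(2) If there are more than $N$ children, only the $N$ rightmost are kept.

(3) If there is no child, the system restarts from one particle at the position of the rightmost parent.

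Rule (3) only serves to define the process at all times. We denote the leftmost and rightmost positions in generation $n$ by $\underline X_n$ and $\overline X_n$. The quenched law is $\mathbf P_\xi$ and the annealed law is $\mathbf P$, with expectations $\mathbf E_\xi$ and $\mathbf E$.

### 1.2 The selection problem of BRW

The selection problem asks how fast the speed $v_N$ of the $N$-system approaches its limit $v$. Brunet and Derrida [6] predicted that $v-v_N\sim c(\log N)^{-2}$ in a constant environment, with $c=\pi^2v/2$ for standard Gaussian steps. Bérard and Gouéré [5] proved this for binary BRW. They used ideas of Pemantle [24] and a theorem of Gantert, Hu and Shi [14]: the probability of surviving above a line of slope $v-\varepsilon$ is $\exp\{-(\sqrt c+o(1))\varepsilon^{-1/2}\}$.

Mueller, Mytnik and Quastel [21] proved the same law for the Fisher–KPP equation with Wright–Fisher noise. Maillard [19] described the finer fluctuations of branching Brownian motion with selection.

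### 1.3 BRW and fronts in random environment

Lv and Hong [17] treated a barrier problem in an environment that varies only in time. They reduce the branching system, by a many-to-one formula, to one path confined to a tube. They estimate the *quenched* cost of confinement, and then apply a quenched second moment argument. Their cost per unit time in a tube of width $L$ is still of order $L^{-2}$. Accordingly the environment changes the constants and leaves the exponents unchanged; see also [18].

For environments varying in both space and time, Comets and Yoshida [9] related survival and growth to the free energy of a directed polymer. In physics, pulled fronts in such environments were linked to the KPZ equation in [25]. The review [22] covers both environmental noise and finite populations. To our knowledge, not even the order of $v-v_N$ had been determined when the two act together.

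We answer this question for the white noise environment by following the scheme of [17]. The confined path is now a continuum directed polymer. A confinement cost of order $1/L$ is familiar in the physics of polymers; see Krug and Tang [16], and Brunet and Derrida [7] for the cylinder. The closest result to our tube estimate is Barraquand's formula [3] for the growth rate of the KPZ equation on an interval with finite boundary parameters. We need absorbing walls, and we also need estimates in which the width and the time grow together.

### 1.4 Structure of this paper

Section 2 states the results and Section 3 gives the many-to-one formula. Section 4 turns the exact confinement rate into a finite-time small deviation principle. The rate itself is computed in Section 5. The theorems on the branching systems are proved in Section 6.

## 2 Basic assumptions and main results

### 2.1 Notations and assumptions

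Our only assumption is the following.

**Condition 1.** *$\sigma>0$ and $r>\sigma^4/24$.*

Since $t^{-1}\log Z(0,0;t,0)\to-\sigma^4/24$ in probability [2], this says that the quenched mean population grows exponentially. Put
$$v:=\sqrt{2r-\frac{\sigma^4}{12}},\qquad \kappa(L):=\frac{3\sigma^2}{4L}+\frac{\pi^2}{2L^2}.$$

The polymer measure $Q_{s,x}^{t,y}$ is the law on continuous paths from $(s,x)$ to $(t,y)$ with finite-dimensional densities
$$\frac{\prod_iZ(t_i,x_i;t_{i+1},x_{i+1})}{Z(s,x;t,y)}.$$
For an open interval $I$, define
$$K(s,x;t,y):=e^{\sigma^4(t-s)/24}Z(s,x;t,y),$$
$$D_I(s,x;t,y):=K(s,x;t,y)\,Q_{s,x}^{t,y}(\text{the path stays in }I).$$
For integers $k<n$, let
$$S_{k,n}:=\iint D_{(0,L)}(k,x;n,y)\,dx\,dy,\qquad S_{n,n}:=L .$$

The heat kernel is $\mathsf p_t$, and $\|\cdot\|_p$ is the norm of $L^p(\mathbf P)$. Constants may depend on $r$ and $\sigma$.

An event holds *with overwhelming probability* (w.o.p.) if, for every $p$, its complement has probability at most $C_pL^{-p}$. The width $L$ will be of order $\log N$ or $1/\varepsilon$. If $\|F\|_p\le C_pL^a$ for all $p$ and $a'>a$, then $|F|\le L^{a'}$ w.o.p.

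### 2.2 Main results

**Theorem 2.1 (speed under selection).** *Under Condition 1, $\underline X_n/n$ and $\overline X_n/n$ converge $\mathbf P$-a.s. to a constant $v_N$ that does not depend on the initial configuration. As $N\to\infty$,*
$$v_N=v-\frac{3\sigma^2}{4\log N}+O\big((\log N)^{-21/20}\big).$$

**Theorem 2.2 (survival above a line).** *Start the free system from one particle at $0$. Let $\varrho_\xi(\varepsilon)$ be the quenched probability that some infinite line of descent is at or above $(v-\varepsilon)n$ in every generation $n$. Under Condition 1,*
$$\lim_{\varepsilon\downarrow0}\varepsilon\log\varrho_\xi(\varepsilon)=-\frac{3\sigma^2}{4},\qquad \mathbf P\text{-a.s.}$$

**Theorem 2.3 (confinement rate).** *For all $\sigma>0$ and $L>0$,*
$$\lim_{n\to\infty}\frac{\log S_{0,n}}n=\lim_{n\to\infty}\frac{\mathbf E\log S_{0,n}}n=-\kappa(L),\qquad\mathbf P\text{-a.s.}$$

**Remark 2.4.** Equivalently, the stochastic heat equation on $(0,L)$ with Dirichlet conditions has Lyapunov exponent
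$$-\frac{\pi^2}{2L^2}-\frac{3\sigma^2}{4L}-\frac{\sigma^4}{24}.$$

**Remark 2.5.** Heuristically, $N$ particles fill a tube of width $L=v^{-1}\log N$, and $v-v_N\approx\kappa(L)/v$. For $\sigma=0$ this is the Brunet–Derrida formula. For $\sigma>0$ the term of order $1/L$ dominates, and the resulting coefficient does not depend on $r$.

**Remark 2.6.** The exponent $21/20$ is not optimized. The proofs use exact properties of white noise, and we make no claim for general i.i.d. lattice environments.

## 3 The many-to-one formula in a moving frame

We use the following facts from [1].

* The field $Z$ has a continuous, strictly positive version that satisfies the Chapman–Kolmogorov identity. The measures $Q_{s,x}^{t,y}$ exist simultaneously for all endpoints and are Markov.
* The kernel $Z(s,\cdot;t,\cdot)$ depends only on the noise during $[s,t]$. The law of $Z$ is invariant under translations and time reversal.
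* For $x\le x'$ and $y\le y'$, with the times omitted,
$$Z(x,y)Z(x',y')\ge Z(x,y')Z(x',y).\tag{3.1}$$
* The sheared noise $\xi^w(t,y):=\xi(t,y+wt)$ is again a white noise. Marking the objects built from it by a superscript $w$, we have
$$Z(s,x+ws;t,y+wt)=e^{-w(y-x)-w^2(t-s)/2}Z^w(s,x;t,y).\tag{3.2}$$

To each child born at $y$ from a parent at $(n,x)$, attach an independent path of law $Q_{n,x}^{n+1,y}$. Every line of descent becomes a continuous path $X(\cdot)$. Given a slope $w$, we call $Y(s):=X(s)-ws$ its *height*. Put $\delta(w):=(v^2-w^2)/2$.

**Lemma 3.1 (Many-to-one).** *Consider a particle of generation $k$ at height $x$ in the free system. Keep those descendants in generation $n$ whose height stays in $I$ during $[k,n]$. The quenched mean measure of their heights is*
$$e^{\delta(w)(n-k)-w(y-x)}D_I^w(k,x;n,y)\,dy .$$

**Proof.** By Campbell's formula and the Markov property, the mean measure of the ancestral paths is $e^{r(n-k)}$ times $Z$ times the polymer measure. Apply (3.2). Its exponential factors cancel in the finite-dimensional densities, so the heights follow $Q^w$. Finally, $r-\sigma^4/24-w^2/2=\delta(w)$. ∎

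Let $(e_i)$ be an orthonormal basis of $L^2(\mathbb R^2)$ made of bounded smooth functions, and put $\xi_i:=\xi(e_i)$.

**Lemma 3.2.** *Let $B$ be a Brownian bridge from $(s,x)$ to $(t,y)$, with expectation $\mathbb E$, and let $a_i:=\sigma\int_s^te_i(s',B_{s'})\,ds'$. For every Borel set $\Gamma$ of paths and every $k\ge0$,*
$$\mathbf E\big[Z(s,x;t,y)Q_{s,x}^{t,y}(\Gamma)\,\big|\,\xi_1,\dots,\xi_k\big]=\mathsf p_{t-s}(y-x)\,\mathbb E\Big[\mathbf 1_\Gamma(B)\,e^{\sum_{i\le k}(a_i\xi_i-a_i^2/2)}\Big].$$

**Proof.** Integrate both sides against $\exp\sum_{i\le k}(c_i\xi_i-c_i^2/2)$. The right side gives $\mathsf p_{t-s}(y-x)\mathbb E[\mathbf 1_\Gamma e^{\sum c_ia_i}]$. For a cylinder set $\Gamma$ the left side gives the same value, by the chaos expansion of $Z$ and independence over disjoint time intervals. Both expressions are finite measures in $\Gamma$, so they agree for all $\Gamma$. Uniqueness of Laplace transforms concludes the proof. ∎

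## 4 The small deviation principle for the associated polymer

### 4.1 Three lemmas and a corollary of Theorem 2.3

We use the tail bounds of Corwin, Ghosal and Hammond [10, Propositions 4.1 and 4.2]. Take $\sigma=1$ and let $\mathfrak h_t(x):=t^{-1/3}\log K(0,0;t,t^{2/3}x)$. For each $t_0>0$ there are $c,s_0>0$ such that, for $t\ge t_0$ and $s\ge s_0$,
$$\mathbf P\Big(\sup_x\big(\mathfrak h_t(x)+\tfrac{x^2}4\big)\ge s\Big)+\mathbf P\Big(\inf_x\big(\mathfrak h_t(x)+\tfrac{3x^2}4\big)\le-s\Big)\le e^{-cs^{3/2}}.\tag{4.1}$$

**Lemma 4.1.** *For integers $k<n$ put*
$$A_{k,n}:=\sup_{x,y\in\mathbb R}\frac{\big|\log\big(K(k,x;n,y)/\mathsf p_{n-k}(y-x)\big)\big|}{(1+|x|+|y|)^{0.01}} .$$
*Then $\|A_{k,n}\|_p\le C_p(n-k)^{1/3}$ for every $p$.*

The next lemma uses convexity to obtain a lower tail bound, in the spirit of Paouris and Valettas [23].

**Lemma 4.2.** *Let $F$ be $\log D_I(s,x;t,y)$ or $\log S_{k,n}$. If $\mathbf P(|F|\ge a)\le1/5$, then $\|F^-\|_p\le C_pa$ for every $p$.*

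For large $L$ we fix the scales
$$j:=\lceil L^{0.88}\rceil,\quad\tau:=\lceil L^{1.3}\rceil,\quad m:=\lceil L^{1.82}\rceil,\quad q:=\lceil L^{0.23}\rceil,$$
$$T:=q(m+\tau)\sim L^{2.05},\qquad\Delta:=L^{0.94},\qquad I^+:=(-j,L+j).$$

**Lemma 4.3.** *Uniformly in $x,y\in[0,L]$, we have $\|\log D_{I^+}(0,x;\tau,y)\|_p\le C_pL^{0.7}$.*

**Corollary 4.4.** *W.o.p. the following two estimates hold:*
$$\sup_x\int D_{I^+}(k,x;n,y)\,dy\le e^{-\kappa(L)(n-k)+\Delta}\qquad(0\le k<n\le5T),\tag{4.2}$$
$$\int_0^1\!\!\int D_{I^+}(0,x;T,y)\,dy\,dx\ge e^{-\kappa(L)T-\Delta}.\tag{4.3}$$

What matters later is that $\Delta\ll L$ although $T\gg L^2$.

### 4.2 The proofs of Lemmas 4.1–4.3 and Corollary 4.4

**Proof of Lemma 4.1.** By (4.1) and Brownian scaling, for $t\ge1$,
$$\Big\|\sup_{|y|\le1}|\log K(0,0;t,y)|\Big\|_p\le C_pt^{1/3}.$$
Time reversal gives the same bound in the starting point. For $x,y\in[0,1]$, (3.1) yields
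$$\frac{K(0,y)K(x,0)}{K(0,0)}\le K(x,y)\le\frac{K(x,0)K(1,y)}{K(1,0)} .$$
Hence the supremum of $|\log(K/\mathsf p_t)|$ over $[0,1]^2$ has $L^p$ norm at most $C_pt^{1/3}$. By translation invariance and (3.2), its law is the same on every unit square. Sum the weighted $p$-th moments over the squares, taking $p>200$. ∎

**Proof of Lemma 4.2.** Put $F_k:=\log\mathbf E[e^F\mid\xi_1,\dots,\xi_k]$. Then $F_k\to F$ a.s. By Lemma 3.2 and Hölder's inequality, $F_k$ is a convex function of $(\xi_1,\dots,\xi_k)$. Gaussian measures are log-concave, so $s\mapsto\mathbf P(F_k\le s)$ is log-concave.

For large $k$ this function is at most $1/4$ at $-a$ and at least $3/4$ at $a$. It is therefore at most $3^{-i}$ at $-(2i+1)a$. By Fatou's lemma, $\mathbf P(F<-(2i+1)a)\le3^{-i}$ for all $i\ge1$. ∎

**Proof of Lemma 4.3.** Let $\lambda:=L^{0.455}$ and $W(z):=e^{\lambda(1+|z|/L)}$. By Lemma 4.1, the event
$$G:=\{A_{k,n}\le\tau^{1/3}L^{0.01}\text{ for all }0\le k<n\le\tau\}$$
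holds w.o.p. On $G$, at these times, $K/\mathsf p$ lies between $1/W(z)$ and $W(z)$ when one endpoint is in $[0,L]$ and the other is $z$.

Put $R_k(z,z'):=(K-D_{I^+})(k,z;k+1,z')$. A path that leaves $I^+$ does so during some $[k,k+1]$. Thus on $G$, with $\mathsf p_0$ the Dirac mass,
$$(K-D_{I^+})(0,x;\tau,y)\le\sum_{k<\tau}\iint W(z)\mathsf p_k(z-x)R_k(z,z')\mathsf p_{\tau-k-1}(y-z')W(z')\,dz\,dz'.$$
By the case $k=0$ of Lemma 3.2, the mean of the right side is at most
$$C\mathsf p_\tau(y-x)\sum_{k<\tau}\mathbb E\big[W(B_k)W(B_{k+1});\ B\text{ leaves }I^+\big],$$
where $B$ is the bridge from $(0,x)$ to $(\tau,y)$.

The bridge leaves $I^+$ with probability at most $2e^{-2j^2/\tau}$. Also $\mathbb EW(B_k)^4\le e^{9\lambda}$, because $\lambda\tau/L^2\to0$. By Hölder's inequality the mean is at most
$$C\tau\,\mathsf p_\tau(y-x)e^{5\lambda-j^2/\tau}.$$

On $G$ we have $K(0,x;\tau,y)\ge\mathsf p_\tau(y-x)e^{-2\lambda}$, and $j^2/\tau\sim L^{0.46}\gg\lambda$. Markov's inequality shows that $D_{I^+}\ge K/2$ with probability tending to one. Since $|\log\mathsf p_\tau(y-x)|\le L^{0.7}$, Lemma 4.2 applies with $a=2L^{0.7}$. This bounds the negative part, and Lemma 4.1 bounds the positive part. ∎

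**Proof of Corollary 4.4.** Write $\kappa=\kappa(L)$ and $D=D_{(0,L)}$.

*Step 1: cutting paths.* Let $K_k^*$ be the supremum of $K(k,\cdot;k+1,\cdot)$ over $(0,L)^2$, and put $F_{k,n}:=\log(K_k^*S_{k+1,n})$. The Markov property gives
$$\sup_x\int D(k,x;n,y)\,dy\le e^{F_{k,n}},\qquad F_{k,n}\le F_{k,l}+F_{l,n}\quad(k<l<n).\tag{4.4}$$
By Lemma 4.1,
$$\|\log K_k^*\|_p\le C_pL^{0.01},\qquad\|(\log S_{0,n})^+\|_p\le C_pL^{0.62}\quad(n\le m).\tag{4.5}$$
Subadditivity and Theorem 2.3 imply $\mathbf EF_{0,m+1}\ge-\kappa(m+1)$. Hence
$$\mathbf E\log S_{0,m}\ge-\kappa m-CL^{0.01}.\tag{4.6}$$
It follows that $\mathbf E|\log S_{0,m}|\le CL^{0.82}$. Lemma 4.2 and (4.5) then give
$$\|\log S_{0,m}\|_p\le C_pL^{0.82}.\tag{4.7}$$

*Step 2: joining paths.* Put $s_i:=i(m+\tau)$, $S^{(i)}:=S_{s_i+\tau,s_{i+1}}$ and
$$\widetilde S_l:=\int_0^1\!\!\int D_{I^+}(0,x;s_l,y)\,dy\,dx.$$
Keep only the paths that stay in $(0,L)$ during each block $[s_i+\tau,s_{i+1}]$.

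Given $\xi$, let $x_0$ be uniform on $[0,1]$. Let the pairs $(y_i,x_{i+1})$ be independent of each other and of $x_0$, with densities $D(s_i+\tau,\cdot;s_{i+1},\cdot)/S^{(i)}$. Write $\widehat E$ for the average over these points. Then
$$\widetilde S_l\ge\prod_{i<l}S^{(i)}\cdot\widehat E\prod_{i<l}D_{I^+}(s_i,x_i;s_i+\tau,y_i).$$
By Jensen's inequality,
$$\log\widetilde S_l\ge\sum_{i<l}\big(\log S^{(i)}+\Gamma_i\big),\qquad\Gamma_i:=\widehat E\log D_{I^+}(s_i,x_i;s_i+\tau,y_i).\tag{4.8}$$
The law of the points is independent of the noise in the gaps $[s_i,s_i+\tau]$. Lemma 4.3 therefore gives $\|\Gamma_i\|_p\le C_pL^{0.7}$.

Take expectations in (4.8), divide by $l$ and let $l\to\infty$. Theorem 2.3 for the width $L+2j$ gives
$$\mathbf E\log S_{0,m}\le-\kappa(L+2j)(m+\tau)+CL^{0.7}.$$
Since $\kappa(L)-\kappa(L+2j)\le Cj/L^2$, we obtain with (4.6)
$$|\mathbf E\log S_{0,m}+\kappa m|\le CL^{0.7}.\tag{4.9}$$

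*Step 3: concentration.* Consider a sum of at most $6q$ independent copies of $\log S_{0,m}+\kappa m$. By (4.7), (4.9) and the Marcinkiewicz–Zygmund inequality, its $L^p$ norm is at most
$$C_p\big(qL^{0.7}+\sqrt q\,L^{0.82}\big)\le C_pL^{0.935}.$$
Together with (4.8) for $l=q$, this proves (4.3).

Next cut $[k,n]$ into pieces of length $m+1$ and a shorter remainder. The same bound, with (4.4) and (4.5), gives
$$\|(F_{k,n}+\kappa(n-k))^+\|_p\le C_pL^{0.935}\qquad(n-k\le5T).$$
Apply this with $L+2j$ in place of $L$. The change in $\kappa$ contributes at most $CTj/L^2\le CL^{0.93}$. A union bound over $(k,n)$ proves (4.2). ∎

## 5 Proof of Theorem 2.3

By (4.4) and Kingman's theorem, it suffices to find the limit of the expectations. Multiplying lengths by $\sigma^2$ and times by $\sigma^4$ reduces the problem to $\sigma=1$. The size of the time step plays no role below, so we keep it equal to one.

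For an integer $u\ge1$, let $Z^u$ be the fundamental solution of the stochastic heat equation on $[0,L]$ with the Robin conditions
$$\partial_yZ=(u-\tfrac12)Z\ \text{ at }0,\qquad\partial_yZ=-(u-\tfrac12)Z\ \text{ at }L .$$
It is given by the chaos series built on the Robin heat kernel, and $\sup_{x,y}\mathbf EZ^u(0,x;1,y)^2<\infty$. Solutions with positive continuous data remain positive and continuous; see [12]. Put $Z^\infty:=e^{-(t-s)/24}D_{(0,L)}$.

We use the invariant measure of the open KPZ equation. It was constructed by Corwin and Knizel [11] on the unit interval, and put in the following form in [4, 8]. See [13] for a direct proof on $[0,L]$.

> Let $B,B'$ be independent standard Brownian motions on $[0,L]$, with expectation $\mathbb E$. Put
> $$U:=B+B',\qquad H:=e^{-uU(L)}\Big(\int_0^Le^{-U}\Big)^{-2u},\qquad\mathcal Z_u(L):=\mathbb EH,$$
> and $\mathbb E_u[\,\cdot\,]:=\mathbb E[H\,\cdot\,]/\mathcal Z_u(L)$. Let $\zeta_t$ solve the Robin equation from $\zeta_0=e^B$, with $B$ sampled under $\mathbb E_u$ independently of $\xi$. Then the law of $\log\zeta_t(\cdot)-\log\zeta_t(0)$ does not depend on $t$.

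Note that $\sup|B|$ and $\sup|U|$ have all exponential moments under $\mathbb E_u$.

*Step 1: the growth rate as an average.* Take $\phi\in C_c^\infty(0,L)$, nonnegative and not zero. Define
$$\Sigma:=\int_0^L\phi e^B,\qquad\Psi(x):=\frac1\Sigma\int_0^x\phi e^B,\qquad R(x):=\frac{\int_0^xe^{-U}}{\int_0^Le^{-U}} .$$
Itô's formula and stationarity show that $\mathbf E\log\int\phi\zeta_t$ is affine in $t$. Its slope $\gamma_u$ satisfies
$$2\gamma_u=\mathbb E_u\Big[\frac1\Sigma\int\phi''e^B-\int(\Psi')^2\Big].\tag{5.1}$$

Let $S^u_n:=\iint Z^u(0,x;n,y)\,dx\,dy$. The difference between $\log S_n^u$ and $\log\int\phi\zeta_n$ is bounded by a constant plus the oscillations of $\log\zeta_0$ and $\log\zeta_n$. Hence
$$\gamma_u=\lim_{n\to\infty}n^{-1}\mathbf E\log S_n^u.$$
In particular, $\gamma_u$ does not depend on $\phi$.

*Step 2: two integrations by parts.* We prove that
$$\gamma_u=-\frac1{24}+\frac12\,\partial_L\log\mathcal Z_u(L).\tag{5.2}$$
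This is Barraquand's formula [3], found there through the log-gamma polymer. We derive it directly from (5.1). A related use of Gaussian integration by parts on the whole line appears in [15].

For a random function $g$, let $\nabla g(x)$ be the derivative of $g(x)$ at $\epsilon=0$ when $B$ is replaced by $B+\epsilon\mathbf 1_{(x,L]}$. Put $\mathcal Tg:=g'+\frac12g+\nabla g$.

Suppose that $g(x)=a(x)G$, where $a$ is adapted and $C^1$, $G$ is Malliavin differentiable, and these quantities and their derivatives have all moments. For $\chi\in C_c^\infty(0,L)$, Itô's formula gives
$$0=\int(\chi'a+\chi a'+\tfrac12\chi a)e^B\,dx+\int\chi ae^B\,dB .$$
Multiply by $G$ and use the duality between the Itô integral and the Malliavin derivative. This yields
$$\mathbb E\int\chi'e^Bg\,dx=-\mathbb E\int\chi e^B\,\mathcal Tg\,dx.\tag{5.3}$$
The identity extends to finite sums of such products.

Direct differentiation gives
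$$\nabla\log H=u(1-2R),\qquad\nabla\log\Sigma=1-\Psi,$$
$$\nabla R=R(1-R),\qquad\nabla\Psi=-\Psi(1-\Psi).$$
For $g:=H/\Sigma$ we therefore have
$$\mathcal Tg=g\beta,\qquad\mathcal T^2g=g(\beta^2+\beta'+\nabla\beta),\qquad\beta:=u(1-2R)+\Psi-\tfrac12 .$$

Both $g$ and $g\beta$ are admissible in (5.3). Apply it first with $\chi=\phi'$ and then with $\chi=\phi$. Since $\beta'=-2uR'+\Psi'$, the term $\int(\Psi')^2$ in (5.1) cancels, and
$$2\gamma_u=\mathbb E_u\int\big[\beta^2-2uR'-2uR(1-R)-\Psi(1-\Psi)\big]\,d\Psi .$$

Let the support of $\phi$ shrink to the point $L$. On this support $R\to1$ and $R'\to R'(L)$ uniformly. Dominated convergence gives
$$2\gamma_u=\int_0^1\big[(s-\tfrac12-u)^2-s(1-s)\big]ds-2u\,\mathbb E_uR'(L)=u^2-\frac1{12}-2u\,\mathbb E_uR'(L).$$
On the other hand, Itô's formula for $H$ as a process in $L$ gives $\partial_L\log\mathcal Z_u=u^2-2u\,\mathbb E_uR'(L)$. This proves (5.2).

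*Step 3: the limit $u\to\infty$.* The operator $\frac14\partial_a^2-e^{-2a}$ has the heat kernel (see [8, 20])
$$\mathsf q_L(a,a')=\frac2{\pi^2}\int_0^\infty e^{-Lk^2/4}\,\mathcal K_{ik}(2e^{-a})\,\mathcal K_{ik}(2e^{-a'})\,k\sinh(\pi k)\,dk,$$
where $\mathcal K$ is the modified Bessel function. We also have, for $A>0$,
$$\Gamma(2u)A^{-2u}=2\int_{\mathbb R}\exp(-4ua-Ae^{-2a})\,da.$$
By the Feynman–Kac formula, $\mathcal Z_u(L)$ is thus proportional to $\iint e^{-2u(a+a')}\mathsf q_L(a,a')\,da\,da'$.

Now $\int_0^\infty z^{2u-1}\mathcal K_{ik}(z)\,dz=2^{2u-2}|\Gamma(u+ik/2)|^2$, and $|\mathcal K_{ik}|\le\mathcal K_0$ justifies Fubini's theorem. Therefore
$$\mathcal Z_u(L)=c_u\int_0^\infty e^{-Lk^2/4}\,\frac{|\Gamma(u+ik/2)|^4}{\Gamma(u)^4}\,k\sinh(\pi k)\,dk,$$
with $c_u$ independent of $L$.

The ratio of Gamma functions is at most $1$ and tends to $1$. So the integral and its $L$-derivative converge to those of
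$$\int_0^\infty e^{-Lk^2/4}k\sinh(\pi k)\,dk=2\pi^{3/2}L^{-3/2}e^{\pi^2/L}.$$
By (5.2),
$$\lim_{u\to\infty}\gamma_u=-\frac1{24}-\frac3{4L}-\frac{\pi^2}{2L^2}.\tag{5.4}$$

*Step 4: exchanging the limits.* For $u\le\infty$, let $N_n^u$ be the Hilbert–Schmidt norm of $Z^u(0,\cdot;n,\cdot)$. The sequence $\mathbf E\log N_n^u$ is subadditive, and $S_n^u\le LN_n^u$. Conversely, Minkowski's inequality gives
$$N_{n+2}^u\le\iint\|Z^u(0,\cdot;1,x)\|_{L^2(0,L)}\,Z^u(1,x;n+1,y)\,\|Z^u(n+1,y;n+2,\cdot)\|_{L^2(0,L)}\,dx\,dy .$$
Conditioning on the noise in $[1,n+1]$ and using Jensen's inequality, we get $\mathbf E\log N_{n+2}^u\le\mathbf E\log S_n^u+C$. Hence
$$\lim_nn^{-1}\mathbf E\log S_n^u=\inf_nn^{-1}\mathbf E\log N_n^u.\tag{5.5}$$

By its chaos expansion, $Z^u$ satisfies the formula of Lemma 3.2 with reflected Brownian motion, and with $\mathbf 1_\Gamma$ replaced by $e^{-(u-1/2)\ell}$, where $\ell$ is the boundary local time. This weight decreases to the indicator of avoiding the boundary. So, for fixed interior endpoints, $Z^u\ge Z^{u+1}\ge Z^\infty$ a.s., and $\mathbf EZ^u\to\mathbf EZ^\infty$.

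It follows that $N_n^u\downarrow N_n^\infty$ a.s., and then $\mathbf E\log N_n^u\downarrow\mathbf E\log N_n^\infty$. The infima over $u$ and $n$ commute. Thus (5.5) gives
$$\lim_nn^{-1}\mathbf E\log S_n^\infty=\lim_u\gamma_u.$$
Since $S_{0,n}=e^{n/24}S_n^\infty$, the theorem follows from (5.4). ∎

## 6 Proof of Theorems 2.1 and 2.2

We compare the $N$-system with killed copies of the free system, following the idea of [5, 24]. The monotone coupling used in [5] is not available, because reproduction depends on position. Our estimates will instead be uniform in the initial configuration.

Define positive slopes $w_\pm(L)$ by
$$\delta(w_+)=\kappa(L),\qquad\delta(w_-)=\kappa(L)+4vL/T .$$
For large $N$, define $L_\pm$ by
$$vL_-+8L_-^{0.94}=\log N=vL_+-3L_+^{0.94}.$$
Write $T_\pm:=T(L_\pm)$ and $w_N^\pm:=w_\pm(L_\pm)$. Then
$$w_N^\pm=v-\frac{3\sigma^2}{4\log N}+O\big((\log N)^{-21/20}\big).\tag{6.1}$$

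### 6.1 The second moment estimate

Call a particle of the free system *$L$-fertile* if it has at least $e^{5vL/2}$ descendants $T+j$ generations later whose lines of descent stay, at all integer times, at or above the line of slope $w_-(L)$ through that particle.

**Lemma 6.1.** *W.o.p., a particle at a given point is $L$-fertile with quenched probability at least $e^{-vL-7\Delta}$.*

**Proof.** Use the slope $w=w_-(L)$ and put $\eta:=4vL/T$. By translation invariance, we may place the particle at time $-j$ and height $-j$. We work on the event that (4.2) and (4.3) hold for $\xi^w$, and that $A^w_{k,k+1}\le L^{0.01}$ for $-j\le k<0$.

On this event, for $-j<k\le0$, a particle at time $k-1$ with height in $[k-1,k]$ has offspring intensity at least $e^{-L^{0.03}}$ on the heights $[k,k+1]$. Thin each Poisson process to this constant intensity and follow a randomly chosen child. With probability at least
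$$\big(\tfrac12e^{-L^{0.03}}\big)^j\ge e^{-\Delta},$$
we obtain a particle at time $0$ whose height is uniform on $[0,1]$.

Start from that particle. Let $V$ be the sum of $e^{wY(T)}$ over its descendants at time $T$ whose heights stay in $I^+$. By Lemma 3.1 and (4.3),
$$\mathbf E_\xi V\ge e^{\eta T-\Delta}.$$

Let $h_k(z)$ be the mean contribution to $V$ of a particle at time $k$ and height $z$. Let $\mu_k$ be the mean measure of the particles at time $k$ that have stayed in $I^+$. By Lemma 3.1 and (4.2),
$$h_k(z)\le e^{wz+\eta(T-k)+\Delta},\qquad\int e^{wz}\mu_k(dz)\le e^{w+\eta k+\Delta}.$$
Iterating the variance formula for Poisson sums, we find
$$\mathbf E_\xi V^2=\sum_{k=0}^T\int h_k(z)^2\mu_k(dz)\le(T+1)\,e^{w(L+j+1)+2\eta T+3\Delta}.$$

By the Paley–Zygmund inequality, $V\ge\frac12e^{\eta T-\Delta}$ with probability at least $e^{-vL-6\Delta}$. Each term of $V$ is at most $e^{v(L+j)}$, and $\eta T=4vL$. On this event the sum therefore has at least $e^{5vL/2}$ terms. ∎

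**Lemma 6.2.** *Start the free system from any $N$ particles. W.o.p., uniformly in their positions, one of them is $L_-$-fertile. Such a particle has at least $N^2$ descendants of the kind described above.*

**Proof.** By Lemma 6.1 and Markov's inequality, w.o.p. at least half of the particles satisfy the quenched bound of that lemma. Their families are independent given $\xi$. So the quenched probability that none is fertile is at most
$$\exp\big(-\tfrac12Ne^{-vL_--7\Delta}\big)=\exp\big(-\tfrac12e^\Delta\big).$$
Finally, $e^{5vL_-/2}\ge N^2$ for large $N$. ∎

### 6.2 Proof of Theorem 2.1

Under $\mathbf P$ the $N$-system is a translation invariant Markov chain. Let $\mathcal F_n$ be generated by the noise and the system up to time $n$.

Let $J_n$ be the maximum of $\sup_{s\in[n,n+1]}|X(s)-X(n)|$ over all children of generation $n$, with $J_n=0$ if there are none. By Lemma 3.2,
$$\mathbf P(J_n>x\mid\mathcal F_n)\le2Ne^{r-x^2/2},\qquad\mathbf E[J_n^2\mid\mathcal F_n]\le C\log(2N).\tag{6.2}$$
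We always have $\underline X_{n+1}\ge\underline X_n-J_n$ and $\overline X_{n+1}\le\overline X_n+J_n$. We say that the system is *full* when it has $N$ particles.

*Step 1: existence of the speed.* By Jensen's inequality, a restart occurs at each step with conditional probability at least $\exp(-Ne^r)$. The restarts cut the process into i.i.d. cycles whose lengths have geometric tails. During a cycle all particles stay within $\sum J_n$ of its starting point, and this sum is integrable by (6.2). The law of large numbers gives the common limit $v_N$.

*Step 2: filling up.* We claim that, from any configuration, the system becomes full within $(\log N)^3$ steps with probability at least $c>0$. Here $c$ does not depend on the large integer $N$.

Until it first becomes full or dies out, the system coincides with the free system. Fix a large $N_0$ and put $N_k:=N_0^{2^k}$. One particle has at least $N_0$ children with positive probability. By Lemma 6.2, any $N_k$ free particles produce at least $N_{k+1}$ within $C(\log N_k)^{2.05}$ steps, except with probability at most $1/\log N_k$. These probabilities sum to less than $1/2$. Stopping at the first $k$ with $N_k\ge N$ proves the claim.

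*Step 3: advance of the leftmost particle.* Suppose that the system is full at time $0$, and embed it in the free system. By Lemma 6.2, w.o.p. the free system has more than $N$ particles at a time at most $2T_+$ whose ancestors in each generation $k$ lie at or above $\underline X_0+w_N^-k$.

Selection must remove one of these particles or one of their ancestors. At the first time $n\ge1$ when it does, no restart has occurred, the system is full, and
$$\underline X_n\ge\underline X_0+w_N^-n.\tag{6.3}$$
Stop at the first time with these three properties and repeat, at most $T_+$ times. W.o.p. we find a time $n\in[T_+,3T_+]$ with the same three properties.

*Step 4: advance of the rightmost particle.* Write $L=L_+$, $T=T_+$ and $w=w_N^+$. We claim that w.o.p., uniformly in the initial configuration,
$$\overline X_n\le\overline X_0+wn+L\quad\text{for all }n\le5T\text{ before the first restart.}\tag{6.4}$$

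Take $\overline X_0=0$. By (6.2), w.o.p. the height of every line of descent in the system oscillates by at most $j$ on each $[k,k+1]$, $k<5T$. Suppose that such a line has $Y(n)>L$ for some $n\le5T$.

Let $s_1$ be the first time at which $Y$ exceeds its running minimum by $L-3$. Let $s_0\le s_1$ be a time at which this minimum is attained, and put $a:=\lfloor Y(s_0)\rfloor-1$. Then $|a|\le L^3$, and $Y$ stays in $a+(0,L)$ during $[s_0,s_1]$. The integers $k:=\lceil s_0\rceil$ and $k':=\lfloor s_1\rfloor$ satisfy
$$k<k',\qquad Y(k')-Y(k)\ge L-3j.$$

W.o.p. (4.2) holds for $\xi^w$ in all the translates $a+I^+$ with integer $|a|\le L^3$. Generation $k$ has at most $N$ particles. By Lemma 3.1, the quenched probability of such a segment with given $(a,k,k')$ is at most
$$Ne^{-w(L-3j)+\Delta}\le e^{-\Delta}.$$
Here we used $N=e^{vL-3\Delta}$ and $(v-w)L=O(1)$. There are only polynomially many triples, which proves (6.4).

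*Step 5: conclusion.* Start from a full configuration. Let $\Theta$ be the first time $n\ge T_+$ at which the system is full and either (6.3) holds or $n>3T_+$. Let $\Lambda\ge0$ be the smallest number such that
$$\underline X_\Theta-\underline X_0\ge w_N^-\Theta-\Lambda,\qquad\overline X_\Theta-\overline X_0\le(w_N^++L_+/T_+)\Theta+\Lambda .$$
By Steps 3 and 4, $\Lambda=0$ w.o.p.

In all cases $\Lambda\le\sum_{n<\Theta}(v+J_n)$. Step 2 gives $\mathbf P(\Theta>n)\le Ce^{-cn/(\log N)^3}$. Therefore, by (6.2),
$$\|\Lambda\|_2\le C\sqrt{\log N}\sum_n\mathbf P(\Theta>n)^{1/2}\le C(\log N)^{7/2}.$$
The Cauchy–Schwarz inequality now shows that $\mathbf E\Lambda\le1$ for large $N$, uniformly in the full initial configuration.

Iterate the construction, obtaining defects $\Lambda_1,\Lambda_2,\dots$. Each round lasts at least $T_+$ steps. Put $\bar\Lambda:=\liminf_ii^{-1}(\Lambda_1+\dots+\Lambda_i)$. Step 1 gives
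$$w_N^--\frac{\bar\Lambda}{T_+}\le v_N\le w_N^++\frac{L_++\bar\Lambda}{T_+}\qquad\text{a.s.}$$
By Fatou's lemma, $\mathbf E\bar\Lambda\le1$. Take expectations, and use (6.1) together with $L_+/T_+=O((\log N)^{-21/20})$. ∎

### 6.3 Proof of Theorem 2.2

Fix $\theta>0$ and let $\varepsilon$ be small.

*Lower bound.* Take $L:=3\sigma^2(1+\theta)/(4v\varepsilon)$. Then $w_-(L')\ge v-\varepsilon$ for all $L'\ge L$. By Lemma 6.1, w.o.p. the initial particle is $L$-fertile with quenched probability at least $e^{-vL-7\Delta}$. In that case at least $N_0:=\lfloor e^{2vL}\rfloor$ particles survive to time $T+j$.

Apply Lemma 6.2 successively with $N_0,N_0^2,N_0^4,\dots$. Whatever the positions of these $N_0$ survivors, the annealed probability that all their lines are eventually killed is at most $C_pL^{-p}$. Survival in all generations gives an infinite line by König's lemma.

Average over the quenched law of the positions, conditioned on fertility. This law depends only on the noise before time $T+j$. By Markov's inequality, w.o.p. the conditional quenched probability of survival is at least $1/2$. Hence, w.o.p.,
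$$\varrho_\xi(\varepsilon)\ge\tfrac12e^{-vL-7\Delta}.$$

*Upper bound.* Take $w=v-\varepsilon$ and choose $L$ with $\kappa(L)=(1+\theta)\delta(w)$. Then $vL\sim3\sigma^2/(4(1+\theta)\varepsilon)$. A surviving line has $Y(k)\ge0$ at all integer times, so one of the following occurs.

(a) It stays in $I^+$ during $[0,T]$.

(b) For some $k<T$, it stays in $I^+$ during $[0,k]$ and $Y(k)\ge L$.

(c) For some $k<T$, it stays in $I^+$ during $[0,k]$, and its position then moves by at least $j-v$ during $[k,k+1]$.

By Lemma 3.1 and (4.2), w.o.p. the quenched probability of (a) is at most $e^{-\theta\delta(w)T+\Delta}\le e^{-vL}$. That of (b) is at most $Te^{-wL+\Delta}$.

For (c), the quenched mean number of candidates at time $k$ is w.o.p. at most $e^\Delta$, and it depends only on the earlier noise. Averaged over the next step, each candidate has at most $2e^{r-(j-v)^2/2}$ children making such a move. Since $j^2\ge L^{1.76}$, the conditional Markov inequality shows that w.o.p. (c) has quenched probability at most $e^{-L^{3/2}}$. Thus, w.o.p.,
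$$\varrho_\xi(\varepsilon)\le e^{-vL+2\Delta}.$$

By the Borel–Cantelli lemma, both bounds hold a.s. along $\varepsilon=1/k$ for all large $k$. The function $\varrho_\xi$ is monotone, and $\theta$ is arbitrary. The theorem follows. ∎
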